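\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ph}{\varphi}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\title{Scaling limit and strict convexity of free energy for gradient models with rough potentials of at least linear growth}
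\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study vector-valued gradient models of finite range on $\Z^d$, $d\ge2$, at low temperature. Strict convexity of the free energy and convergence to a Gaussian free field are known for non-convex potentials that are globally $C^3$ and grow at least quadratically, on tori whose side length is a power of a large integer.

We prove both statements for Borel potentials with values in $\R\cup\{+\infty\}$ that are $C^2$ only near the imposed deformation and lie above their tangent plane there by $\omega\min(|z|^2,|z|)$. The limits are taken over all side lengths, and the linear rate of growth is optimal. Although the potential is rough, the free energy is $C^\infty$ in the deformation and analytic in the temperature. Its Hessian determines the limiting field, and the torus measures converge locally in total variation. The proof is a self-contained renormalisation group analysis that uses no blocks and no tuning of the Gaussian measure.
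\end{abstract}

\section{Introduction}

A gradient model gives a field $\ph:\Z^d\to\R^m$ the formal weight
$$\exp\Big(-\beta\sum_x\cU(\bar F+D\ph(x))\Big),$$
where $D\ph(x)$ lists finitely many discrete derivatives and $\bar F$ represents an imposed linear deformation. For $m=1$ the field describes an interface, and for $m=d$ the displacements in a crystal. We ask whether the free energy is strictly convex in $F$ and whether the field is Gaussian on large scales.

For scalar fields with uniformly convex potential the answer to both questions is yes \cite{FS97,DGI00,NS97,GOS01}. Under a mild regularity assumption the free energy is $C^2$ and its Hessian gives the limiting covariance \cite{AW22}.

Without convexity there can be phase transitions \cite{BK07}. Positive results hold at high temperature \cite{CDM09,CD12}. At zero tilt the scaling limit is known for Gaussian mixtures \cite{BS11} and, by recent work of Buchholz, Cotar and Schweiger \cite{BCS26}, for even scalar potentials with $V'(s)\ge\alpha s$ on $[0,\infty)$ and $V''$ bounded. Some subquadratic potentials have been treated by writing them exactly as Gaussian mixtures \cite{BSp12,AW23}.

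The low temperature theory was initiated by Adams, Koteck\'y and M\"uller \cite{AKM16}, continued in \cite{Hil16}, and extended to vector fields by Adams, Buchholz, Koteck\'y and M\"uller \cite{ABKM}. These works take limits along subsequences of the tori of side $L^N$, with $L$ large. Hilger \cite{Hil20} obtained convergence along the whole sequence $L^N$. For scalar nearest-neighbour models with $\cU\in C^6$, Adams and Koller \cite{AK} identified the limiting covariance through the Hessian of the free energy. They also proved a scaling limit for subsequential infinite-volume measures, which we do not discuss here. All these papers need three things:
\begin{enumerate}
\item $\cU$ is finite and at least $C^3$ everywhere, with bounds on the growth of its derivatives;
\item $\cU$ exceeds its tangent plane by $\omega|z|^2$;
\item the side length of the torus is a power of $L$.
\end{enumerate}

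We remove all three restrictions. Outside a neighbourhood of $\bar F$ the potential may be discontinuous, singular or infinite, so hard cores and orientation constraints are allowed. It need only exceed its tangent plane linearly at infinity, and with any smaller exponent the theorem is false. The conclusions are also stronger. In \cite{ABKM,Hil20} a $C^r$ free energy requires a $C^{r+3}$ potential, while here it is always $C^\infty$, and analytic in $\beta$. The Hessian formula of \cite{AK} is extended to vector fields and finite range, and the Gibbs measures themselves converge.

Our proof belongs to the renormalisation group method of Brydges and Yau \cite{BY90,Bry09}. From that method and its later developments we take polymer gases, extraction of local terms, Taylor seminorms and finite-range decompositions \cite{BGM04,Bau13}. The comparison of the flows on tori and on $\Z^d$ follows \cite{BS15,Hil20}. For the dipole gas, analyticity goes back to \cite{GK83,BY90}; see also \cite{Dim09}. Three features of our argument are, to our knowledge, new in this problem.
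\begin{itemize}
\item Large fields are controlled by a convex family of weights that is closed under integration, so that the whole cost of integration is paid in a single estimate (Lemma \ref{lem:gauss}). This combines the idea of transporting weights by Gaussian integration \cite{ABKM} with the use of Gaussian mixtures for slow growth \cite{BSp12}.
\item Polymers are arbitrary sets of sites. The flow therefore keeps full translation invariance and does not depend on the arithmetic of the side length.
\item The Gaussian measure stays fixed. We control the marginal direction by showing that every small trajectory approaches the trajectory of a quadratic potential.
\end{itemize}

\paragraph{Structure of the paper}
Section \ref{sec:setting} states the results and derives them from a representation of the partition function, Theorem \ref{thm:rep}. Section \ref{sec:rg} proves this representation.

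\paragraph{Notations}
We write $\nabla$ for forward differences and $\partial$ for ordinary derivatives. Lattice distances refer to the maximum norm, and $(\cdot,\cdot)$ is the $\ell^2$ or $L^2$ pairing. A quadratic form $q$ is identified with its symmetric matrix, whose operator norm is $|q|$. Constants $c,C$ may change from line to line.

\section{Setting and results}\label{sec:setting}

\subsection{Gradient models}

Fix $d\ge2$, $m\ge1$, $R_0\ge1$ and a set of multi-indices $\mathcal I$ with
$\{e_1,\dots,e_d\}\subset\mathcal I\subset\{0,\dots,R_0\}^d\setminus\{0\}$. Put $\cG=(\R^m)^{\mathcal I}$ and $D\ph(x)=(\nabla^\alpha\ph(x))_{\alpha\in\mathcal I}$. For $F\in\R^{m\times d}$ let $u_F(x)=Fx$ and $\bar F=Du_F\in\cG$.

Let $\T_n=(\Z/n\Z)^d$, where $n$ is any integer with $n\ge n_0:=200R_0$, and let $\chi_n$ be the space of maps $\T_n\to\R^m$ with sum zero. Given a Borel function $\cU:\cG\to\R\cup\{+\infty\}$, define a probability measure on $\chi_n$ and its free energy by
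$$\gamma^F_{n,\beta}(d\ph)=\frac{e^{-\beta\sum_{x\in\T_n}\cU(\bar F+D\ph(x))}}{Z_{n,\beta}(F)}\,d\ph,
\qquad W_{n,\beta}(F)=-\frac{\log Z_{n,\beta}(F)}{\beta n^d}.$$
The proofs will show that $0<Z_{n,\beta}(F)<\infty$ in the regime considered.

\begin{defn}
The set $\Omega$ of \emph{stable deformations} consists of those $F$ for which $\cU$ is finite and $C^2$ near $\bar F$ and, for some $\omega>0$,
\begin{equation}\label{eq:stable}
\cU(\bar F+z)-\cU(\bar F)-\partial\cU(\bar F)z\ \ge\ \omega\min(|z|^2,|z|)\qquad\text{for all }z\in\cG.
\end{equation}
\end{defn}

The set $\Omega$ is open and $\omega$ can be chosen locally uniformly. Indeed, for $F'$ near $F\in\Omega$ and small $z$ one uses the continuity of $\partial^2\cU$. For the other $z$ one applies \eqref{eq:stable} to $z+\bar F'-\bar F$, which produces an error $o(1)(1+|z|)$ as $F'\to F$.

\subsection{Main results}

Let $\Omega'$ be an open set with compact closure in $\Omega$. In the next three theorems, $\beta_0$ and $c>0$ are suitable constants depending on $\cU$ and $\Omega'$.

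For a positive definite quadratic form $\cH$ on $\R^{m\times d}$, consider the operator on $\T^d=(\R/\Z)^d$ associated with the form $v\mapsto\int\cH(\partial v)$. We denote its inverse on functions of mean zero by $\mathcal C_{\cH}$.

\begin{thm}[Scaling limit]\label{thm:scaling}
For $\beta>\beta_0$ and $F\in\Omega'$ there is a quadratic form $\cH_{\beta,F}\ge c|\cdot|^2$ with the following property. If $f\in C^\infty(\T^d;\R^m)$ has mean zero and $f_n(x)=n^{-(d+2)/2}f(x/n)$, then
$$\lim_{n\to\infty}\E_{\gamma^F_{n,\beta}}e^{(f_n,\ph)}=\exp\Big(\frac1{2\beta}(f,\mathcal C_{\cH_{\beta,F}}f)\Big).$$
As $\beta\to\infty$, $\cH_{\beta,F}(G)\to\partial^2\cU(\bar F)(\bar G,\bar G)$ uniformly in $F\in\Omega'$.
\end{thm}

\begin{thm}[Smoothness and strict convexity of the free energy]\label{thm:free}\hfill
\begin{enumerate}
\item[(i)] For $\beta>\beta_0$ and $F\in\Omega'$ the limit $W_\beta(F)=\lim_{n\to\infty}W_{n,\beta}(F)$ exists. It is $C^\infty$ in $F$ and real-analytic in $\beta$, and
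$$\partial_F^2W_\beta(F)(G,G)=\cH_{\beta,F}(G)\ge c|G|^2.$$
\item[(ii)] Suppose in addition that $\cU\in C^r(\cG)$ for some $r\ge2$, with $|\partial^j\cU(z)|\le Ce^{C(|\cU(z)|+|z|)}$ for $j\le r$. Then, after increasing $\beta_0$, every $W_{n,\beta}$ is $C^r$ on $\Omega'$ with Hessian at least $c$, and its derivatives up to order $r$ converge to those of $W_\beta$.
\end{enumerate}
\end{thm}

\begin{thm}[Thermodynamic limit]\label{thm:gibbs}
For $\beta>\beta_0$, $F\in\Omega'$ and every finite $S\subset\Z^d$, the law of $(\bar F+D\ph(x))_{x\in S}$ under $\gamma^F_{n,\beta}$ converges in total variation as $n\to\infty$. The limits define a translation invariant gradient Gibbs measure with mean $\bar F$.
\end{thm}

\begin{remark}[Comparison]
In \cite{ABKM,Hil20} it is assumed that $\cU\in C^r$ with $r\ge3$, that the derivatives of orders $3$ to $r$ are bounded by $e^{o(|z|^2)}$, and that $\cU(z)-\cU(0)-\partial\cU(0)z\ge\omega|z|^2$. Then $0\in\Omega$ and the hypothesis of (ii) holds. So Theorems \ref{thm:scaling} and \ref{thm:free} contain both main theorems of \cite{Hil20}. A new example with $0\in\Omega$ is $\cU(z)=\sqrt{1+|z|^2}+g(z)$, where $g:\cG\to[0,\infty]$ is any Borel function that vanishes near $0$.
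\end{remark}

\begin{remark}[Linear growth is optimal]
This is the familiar fracture mechanism. Let $\cU(z)=(1+|z|^2)^{p/2}$ with $0<p<1$. At $F=0$ it satisfies \eqref{eq:stable} with $\min(|z|^2,|z|^p)$ on the right, and $|\cU(z+b)-\cU(z)|\le|b|^p$. Let $v\in\chi_n$ equal $-u_F$ plus a constant on $\{0,\dots,n-1\}^d$. Then $\bar F+Dv$ vanishes except at $O(n^{d-1})$ sites, where it is $O(n)$. Shifting $\ph$ by $v$ gives $W_{n,\beta}(F)-W_{n,\beta}(0)=O(n^{p-1})$. Strict convexity of the limit therefore fails at every temperature.
\end{remark}

\subsection{Key theorem and proofs of the main results}

\subsubsection{Representation of the partition function}

Let $\cQ$ be a quadratic form on $\cG$ with $\omega_0|z|^2\le\cQ(z)\le\omega_0^{-1}|z|^2$, and let $\cA=D^*\cQ D$. The symbol of $\cA$ satisfies $c|p|^2\le\cA(p)\le C|p|^2$ on $[-\pi,\pi]^d$. Let $\xi$ be the centred Gaussian field on $\chi_n$ with covariance $\cA^{-1}$. A \emph{field on $\T_n$ with tilt $G$} is the sum of $u_G$ and an $n$-periodic map.

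Let $\mathbf E_M$ be the Banach space of Borel functions $\cK:\cG\to\mathbb C$ with finite norm
$$\|\cK\|_M=\sup_z|\cK(z)|\,e^{-\frac12\cQ(z)+M|z|}.$$
To include observables, fix a cube $S\ni0$ and assume $n\ge4\diam S$. For a bounded Borel function $\Theta:\cG^S\to\mathbb C$ put $\Theta_x(\ph)=\Theta((D\ph(x+y))_{y\in S})$. For a field $u$ on $\T_n$ define
$$\cZ_n(\cK,\Theta,u)=\E\prod_{x\in\T_n}\big(1+\cK(D(u+\xi)(x))\big)\big(1+\Theta_x(u+\xi)\big).$$
We omit $\Theta$ when it vanishes; it is needed only for Theorem \ref{thm:gibbs}. We also write $\cK_G=\cK(\cdot+\bar G)$.

For a complex quadratic form $q$ on $\R^{m\times d}$ with $|q|<\omega_0$, define $\cK^q$ by $\cK^q(D\ph(x))=e^{-q(\nabla\ph(x))/2}-1$, and put $\cA^q=\cA+\nabla^*q\nabla$. Gaussian integration gives
\begin{equation}\label{eq:gaussZ}
\cZ_n(\cK^q,u_G)=e^{n^d(g_n(q)-q(G)/2)},\qquad g_n(q)=-\frac1{2n^d}\sum_{p\ne0}\operatorname{tr}\log\big(\cA^{-1/2}\cA^q\cA^{-1/2}\big)(p),
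\end{equation}
where $p$ runs over the dual torus. These are Riemann sums of a bounded function that is continuous away from $p=0$. Hence $g_n$ converges locally uniformly to a holomorphic function $g$.

\begin{thm}[Representation of the partition function]\label{thm:rep}
There are $M,\epsilon,C>0$, depending only on $d,m,R_0,\omega_0$, with the following property. On the set $\{\|\cK\|_M<\epsilon,\ \|\Theta\|_\infty<\epsilon^{|S|}\}$ there are bounded holomorphic maps $\lambda$, $\tau$, $q$ into the scalars, the $m\times d$ matrices and the quadratic forms respectively. They are independent of $n$ and real for real data. They satisfy $|q|\le\omega_0/2$, and $|q|\le C\|\cK\|_M$ if $\Theta=0$. For a field $u$ with tilt $G$ define $\cR_n(u)$ by
\begin{equation}\label{eq:rep}
\cZ_n(\cK,\Theta,u)=e^{n^d(\lambda+\tau\cdot G)}\,\cZ_n(\cK^q,u)\,(1+\cR_n(u)).
\end{equation}
\begin{enumerate}
\item[(a)] $|\cR_n(0)|\le\frac12$ for all $n$.
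\item[(b)] For every $B$ there are $C_B,n_B$, independent of $(\cK,\Theta)$, such that $|\cR_n(u)|\le C_Bn^{-1/2}$ whenever $n\ge n_B$, $|\nabla u|\le Bn^{-d/2}$ and $|\nabla^2u|\le Bn^{-d/2-1}$.
\item[(c)] If $\|\cK\|_{M+1}<\epsilon$, then $\lambda(\cK_G)$ and $q(\cK_G)$ are defined and $C^\infty$ for $G$ near $0$.
\end{enumerate}
\end{thm}

In particular
\begin{equation}\label{eq:P}
P_n(\cK,\Theta):=n^{-d}\log\cZ_n(\cK,\Theta,0)=\lambda+g_n(q)+n^{-d}\log(1+\cR_n(0))
\end{equation}
is holomorphic, bounded uniformly in $n$, and converges uniformly to $P=\lambda+g(q)$. By Cauchy's estimates its derivatives are uniformly bounded and converge on every smaller ball.

\subsubsection{Conclusions}

For $F\in\Omega'$ and $\beta\ge1$ put
$$\cQ=\partial^2\cU(\bar F),\qquad V(z)=\beta\Big[\cU\big(\bar F+\tfrac z{\sqrt\beta}\big)-\cU(\bar F)-\partial\cU(\bar F)\tfrac z{\sqrt\beta}\Big],\qquad\cK=e^{\cQ/2-V}-1.$$
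The constants $\omega_0$ and $\omega$ can be chosen independent of $F\in\Omega'$. We have $V(z)\ge\omega\min(|z|^2,\sqrt\beta|z|)$, and $V\to\cQ/2$ locally uniformly as $\beta\to\infty$. Hence
$$\|\cK\|_{M+1}=\sup_z|e^{-V(z)}-e^{-\cQ(z)/2}|\,e^{(M+1)|z|}\longrightarrow0$$
uniformly on $\Omega'$. Choose $\beta_0$ so that for $\beta>\beta_0$ this norm is less than $\epsilon/2$ and $e^{-V/2+(M+3)|z|}$ is uniformly bounded. With $q=q(\cK)$ define
$$\cH_{\beta,F}(G)=\cQ(\bar G)+q(G).$$
This is at least $\frac{\omega_0}2|G|^2$, and it tends to $\cQ(\bar G)$ uniformly on $\Omega'$.

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
Subtracting its mean from $f_n$ does not change $(f_n,\ph)$, so we may assume $f_n\in\chi_n$. Put $u=\beta^{-1/2}\cA^{-1}f_n$. Rescaling the field and completing the square gives
$$\E_{\gamma^F_{n,\beta}}e^{(f_n,\ph)}=e^{(u,\cA u)/2}\,\cZ_n(\cK,u)/\cZ_n(\cK,0).$$
On non-zero modes the symbols of $\nabla\cA^{-1}$ and $\nabla^2\cA^{-1}$ are bounded by $Cn$ and $C$, and the Fourier series of $f$ converges absolutely. So Theorem \ref{thm:rep}(b) applies to $u$, and we may replace $\cK$ by $\cK^q$ at the cost of a factor $1+O(n^{-1/2})$. Undoing the shift, we obtain the Gaussian Laplace transform $\exp(\frac1{2\beta}(f_n,(\cA^q)^{-1}f_n))$.

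For fixed $k\in\Z^d\setminus\{0\}$ the matrix $n^2\cA^q(2\pi k/n)$ converges to the symbol of $\mathcal C_{\cH_{\beta,F}}^{-1}$, because differences of order two or more contribute $O(1/n)$. Dominated convergence in Fourier space completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Since $\sum_xD\ph(x)=0$ on $\chi_n$, for small $G$ we have
\begin{equation}\label{eq:W}
W_{n,\beta}\big(F+\tfrac G{\sqrt\beta}\big)=\cU(\bar F)+\partial\cU(\bar F)\tfrac{\bar G}{\sqrt\beta}+\tfrac1\beta\big(\tfrac12\cQ(\bar G)-P_n(\cK_G)-c_n\big).
\end{equation}
Here $c_n=n^{-d}\log\int_{\chi_n}e^{-\beta(\ph,\cA\ph)/2}d\ph$ converges, being a Riemann sum with a logarithmic singularity. So $W_\beta$ exists, and it is $C^\infty$ by Theorem \ref{thm:rep}(c).

If we replace $\beta$ by $(1+s)\beta$ but keep the rescaling of the field, then $\cK$ becomes $e^{\cQ/2-(1+s)V}-1$. As $V^je^{-V}/j!\le2^je^{-V/2}$, this is a holomorphic function of $s$ near $0$ with values in $\mathbf E_M$. Analyticity in $\beta$ follows.

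To find the Hessian, let $h_n(G)=\lambda(\cK_G)+g_n(q(\cK_G))$. Near $0$ it converges in $C^2$ to $h(G)=P(\cK_G)$. Fix $G$, put $G_n=n^{-d/2}G$, and apply \eqref{eq:rep} and \eqref{eq:gaussZ} to both sides of the identity $\cZ_n(\cK_{\pm G_n},0)=\cZ_n(\cK,u_{\pm G_n})$. This yields
$$n^dh_n(\pm G_n)=n^d\big(h_n(0)\pm\tau\cdot G_n\big)-\tfrac12q(G)+o(1).$$
Adding the two equations gives $\partial^2h(0)(G,G)=-q(G)$. With \eqref{eq:W} this proves (i).

Under the hypothesis of (ii) we have $|\partial^jV|\le C(1+|z|)e^{CV/\beta}$ for $1\le j\le r$. To see this, treat $|z|\le\sqrt\beta$ and $|z|>\sqrt\beta$ separately and use \eqref{eq:stable} in the second case. For large $\beta$ it follows that $|\partial^j\cK|\le C(1+|z|)^je^{\cQ/2-V/2}$. Also $\partial^j\cK\to0$ locally uniformly. Hence $\|\partial^j\cK\|_{M+2}\to0$ as $\beta\to\infty$, uniformly on $\Omega'$. Thus $G\mapsto\cK_G\in\mathbf E_M$ is $C^r$ near $0$, and its derivatives at $0$ are small. Now (ii) follows from \eqref{eq:W}, the chain rule and the sentence after \eqref{eq:P}.
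\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
We may take $S$ to be a cube containing $0$. By translation invariance, the expectation of $\Theta_0(\sqrt\beta\ph)$ is $\partial_sP_n(\cK,s\Theta)|_{s=0}$. This converges uniformly over $\|\Theta\|_\infty\le1$, so the marginals are Cauchy in total variation. The DLR equations are identities between expectations of bounded local Borel functions, so they pass to the limit. Differentiating $P_n$ in the direction $|z|^2(1+\cK(z))\in\mathbf E_M$ bounds the second moment of $D\ph(0)$ uniformly in $n$. Hence the mean passes to the limit as well.
\end{proof}

\section{Renormalisation group analysis}\label{sec:rg}

Let $L$ be a large integer and put
$$\ell_k=2R_0L^k,\qquad A=L^{d+1}.$$
\emph{In this section $c$ and $C$ depend only on $d,m,R_0,\omega_0$, and not on $L$.} We choose $L$ large in terms of these constants, and then the radii $\epsilon_1,\epsilon_2,\dots$ successively small in terms of $L$.

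The lattice $\Lambda$ is $\Z^d$ or $\T_n$. On $\Z^d$ a field is any map into $\R^m$, and all scales $k\ge0$ are used. On $\T_n$ we use the scales $k\le N$, where $100\ell_N\le n<100\ell_{N+1}$.

\subsection{Single step estimates}

\subsubsection{Finite-range decomposition}

We use a simple variant of the polynomial construction of \cite{Bau13}. For an integer $h\ge1$ the formula
$$f_h(\sin^2\vartheta)=h^{-2}+(1-h^{-2})\frac{\sin^2h\vartheta}{h^2\sin^2\vartheta}$$
defines a polynomial of degree less than $h$. It satisfies $f_h(0)=1$ and $0<f_h(t)\le\min(1,2/(h^2t))$ on $(0,1]$. Put
$$\varrho_{-1}=1,\qquad\varrho_0(t)=1-t/2,\qquad\varrho_k=\varrho_{k-1}f_{h_k}^{2d+1},\quad h_k=\lfloor L^k/(4d+2)\rfloor\quad(k\ge1).$$
Then $\deg\varrho_k\le L^k$. Fix a constant $a_0\ge\|\cA\|$ and define
$$\rho_k=\varrho_k(\cA/a_0),\qquad\mathcal C_k=\cA^{-1}(\rho_{k-1}-\rho_k)\qquad(k\ge0).$$
Both are non-negative operators of range at most $\ell_k$, given by polynomials in $\cA$, and $\mathcal C_0=(2a_0)^{-1}\mathrm{Id}$. The symbol of $\rho_k$ is at most $C(1+\ell_k|p|)^{-4d-2}$, so its kernel satisfies
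\begin{equation}\label{eq:kernel}
|\nabla^\alpha\rho_k(x)|\le C\ell_k^{-d-|\alpha|}\qquad(|\alpha|\le2d+2).
\end{equation}
The kernels on $\T_n$ are the periodisations of those on $\Z^d$.

Let $\xi_k$ be independent centred Gaussian fields with covariances $\mathcal C_k$. On $\T_n$ we use these for $k\le N$ and add a last field $\xi_{N+1}$ with covariance $\cA^{-1}\rho_N$ on $\chi_n$. Partial sums are denoted by $\xi_{\le k}$, $\xi_{(j,k]}$ and $\xi_{>j}$. On $\T_n$, modulo constant fields, $\xi_{>j}$ has covariance $\cA^{-1}\rho_j$ and $\xi=\xi_{>-1}$.

\subsubsection{Polymers and weights}

A \emph{$k$-polymer} is a finite non-empty set $X\subset\Lambda$ that is connected when points at distance at most $10\ell_k$ are joined. Sets at distance greater than $10\ell_k$ are \emph{$k$-separated}. Let $s_k(X)$ be the least number of sets of diameter at most $\ell_k$ needed to cover $X$. It is subadditive in $X$. A $k$-polymer is \emph{small} if $s_k(X)=1$. Every $k$-polymer satisfies
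\begin{equation}\label{eq:size}
s_{k+1}(X)\le\lceil s_k(X)/4\rceil .
\end{equation}
Indeed, join two sets of a minimal cover if they are not $k$-separated. A walk around a spanning tree lists all of them in a sequence of length at most $2s_k(X)$. The union of eight consecutive sets has diameter at most $78\ell_k\le\ell_{k+1}$.

For $\psi:\Lambda\to\R^{m\times d}$ define the seminorms
$$[\psi]_{k,X}=\ell_k^{d/2}\max_{\dist(y,X)\le\ell_k}\max\big(|\psi(y)|,\ell_k|\nabla\psi(y)|\big),\qquad
\nu_k(X,\psi)=\ell_k^{-d}\sum_{\dist(y,X)\le\ell_k}[\psi]_{k,\{y\}},$$
and for a field $\ph$ put $|\ph|_{k,X}=[\nabla\ph]_{k,X}$. Counting sites gives
\begin{equation}\label{eq:semi}
[\psi]_{k,X}\le\nu_k(X,\psi)\le Cs_k(X)[\psi]_{k,\Lambda},\qquad[\psi]_{k,X}\le L^{-d/2}[\psi]_{k+1,X}.
\end{equation}

A \emph{$k$-label} in a finite set $X$ is a tuple $\gamma=(\kappa,X_0,\dots,X_k)$. Here $X_j\subset X$ may be empty, and $\kappa:\Lambda\to\{1,\frac12,\frac13,\dots\}$ equals $1$ outside $X$. Put
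$$\mu(\gamma)=\sum_{x:\kappa_x<1}\kappa_x^{-1},\qquad\mathsf s(\gamma)=\sum_{j\le k}s_j(X_j),$$
$$w_\gamma(\ph)=e^{-C_*(\mu(\gamma)+\mathsf s(\gamma))}\,\E\exp\Big(\frac12\sum_x(1-\kappa_x)\cQ\big(D(\ph+\xi_{\le k})(x)\big)+\sum_{j\le k}\nu_j\big(X_j,\nabla(\ph+\xi_{(j,k]})\big)\Big).$$
The constant $C_*$ is fixed in Lemma \ref{lem:gauss}. Let $\cW_k(X)$ be the set of countable convex combinations of the functions $w_\gamma$. Its elements are called \emph{weights}. They have the following properties.
\begin{enumerate}
\item[(W1)] Weights are convex and even, so $w(t\ph)\le w(\ph)$ for $|t|\le1$. If $X\subset X'$, then $1\in\cW_k(X)\subset\cW_k(X')$.
\item[(W2)] If $X,X'$ are $k$-separated, $w\in\cW_k(X)$ and $w'\in\cW_k(X')$, then $ww'\in\cW_k(X\cup X')$.
\item[(W3)] If $w\in\cW_k(X)$ and $\tilde w(\ph)=\E w(\ph+\xi_{k+1})$, then both $\tilde w$ and $e^{\nu_{k+1}(X,\nabla\ph)-C_*s_{k+1}(X)}\tilde w(\ph)$ belong to $\cW_{k+1}(X)$. On a torus we assume $k<N$ here.
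\end{enumerate}
For (W2), note that the integrand in $w_\gamma$ involves only sites within $3\ell_k$ of $X$. So the two integrands are independent, while $\mu$, $s_j$ and $\nu_j$ are additive. For (W3), extend each label by $X_{k+1}=\emptyset$ or $X_{k+1}=X$.

All weights in $\cW_k(X)$ are dominated by the function $\bar w$ obtained by taking $\kappa=0$ on $X$ and $X_j=X$, and dropping the prefactor. The covariance of $\cQ^{1/2}D\xi_{\le k}$ is at most $1-\min_{[0,1]}\varrho_k<1$. Hence $\bar w$ is a finite convex function of finitely many variables, and so is $\E\bar w(\cdot+\xi_{k+1})$ in the situation of (W3). This justifies differentiating under the expectations below.

The next lemma is the only multiscale large field estimate that we need.

\begin{lemma}\label{lem:gauss}
The constant $C_*$ can be chosen independent of $L$ so that the following holds for $\Lambda=\T_n$, $k\le N$, $w\in\cW_k(\Lambda)$ and every field $u$.
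\begin{enumerate}
\item[(i)] If $|u|_{k,\Lambda}\le1$, then $w(u)\le\E w(u+\xi_{>k})\le1$.
\item[(ii)] If $|u|_{N,\Lambda}\le B\le L^{Nd/2}$, then $\E w(u+\xi_{>k})\le C_{L,B}$.
\end{enumerate}
By locality, $w(0)\le1$ also holds for all weights on $\Z^d$.
\end{lemma}

\begin{proof}
We use two standard facts about centred Gaussian vectors $\Psi$. First, increasing the covariance increases the expectation of a convex function, by Jensen's inequality. Second, Gaussian concentration gives, for a seminorm $\cN$,
$$\log\E e^{t\cN(\Psi)}\le t\,\E\cN(\Psi)+\tfrac12t^2\sup\{\operatorname{Var}\theta(\Psi):\ \theta\text{ linear},\ |\theta|\le\cN\}.$$
It suffices to treat $w=w_\gamma$. Write $\mu=\mu(\gamma)$ and $\mathsf s=\mathsf s(\gamma)$. For a family $\Psi=(\psi_j)_{0\le j\le k}$ of matrix-valued fields put $\cN(\Psi)=\sum_j\nu_j(X_j,\psi_j)$. The operators $\rho_j$ act on such fields column by column.

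\emph{Step 1. If the covariance of $\Psi$ is at most $C(\rho_{\max(i,j)})_{i,j}$, then $\E e^{2\cN(\Psi)}\le e^{C\mathsf s}$.}

By the two facts, it suffices to bound the mean and the variances by $C\mathsf s$ when the covariance equals $(\rho_{\max(i,j)})$. On a cube $\Delta$ with side comparable to $\ell$ we have the elementary inequality
$$\max_\Delta|f|\le C\sum_{\alpha\in\{0,1\}^d}\ell^{|\alpha|-d}\sum_\Delta|\nabla^\alpha f|.$$
With \eqref{eq:kernel} it gives $\E[\psi_j]_{j,\{y\}}\le C$, and so $\E\cN(\Psi)\le C\mathsf s$.

Next, \eqref{eq:kernel} and the finite range of $\rho_j$ imply
\begin{equation}\label{eq:l1}
\nu_j(\Lambda,\nabla^\alpha\rho_j\psi)\le C\ell_j^{-d/2-|\alpha|}\|\psi\|_{\ell^1}\qquad(|\alpha|\le1).
\end{equation}
If $\theta(\Psi)=\sum_j(\theta_j,\psi_j)$ is dominated by $\cN$, then $|(\theta_j,\cdot)|\le\nu_j(X_j,\cdot)$. Applying \eqref{eq:l1} to point masses therefore gives $[\rho_j\theta_j]_{j,\Lambda}\le C$. For $i\le j$ we deduce from \eqref{eq:semi} that
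$$|(\theta_i,\rho_j\theta_j)|\le\nu_i(X_i,\rho_j\theta_j)\le Cs_i(X_i)L^{-(j-i)d/2}.$$
Summation gives $\operatorname{Var}\theta(\Psi)\le C\mathsf s$.

\emph{Step 2. Two families to which Step 1 applies.}

The first is $(\nabla\xi_{>j})_j$. Indeed, since $\cA(p)\ge c|p|^2$, the independent increments $\nabla\xi_i$ have covariance at most $C(\rho_{i-1}-\rho_i)$, where we set $\rho_{N+1}=0$.

For the second, let $\Pi:\cG\to\R^{m\times d}$ be the linear map with $\Pi\cQ^{1/2}D\ph=\nabla\ph$, and let $\zeta$ be standard $\cG$-valued white noise on $\Lambda$. The family $(\rho_j\Pi\zeta)_j$ has covariance at most $C(\rho_i\rho_j)\le C(\rho_{\max(i,j)})$. The last inequality holds because the $\rho_j$ commute and decrease, and because $\min(r,r')-rr'$ is a positive semi-definite kernel on $[0,1]$.

Put $\Phi(z)=\cN((\rho_j\Pi z)_j)$. Step 1 and \eqref{eq:l1} give
\begin{equation}\label{eq:Phi}
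\E e^{2\Phi(\zeta)}\le e^{C\mathsf s},\qquad\Phi(z)\le C\|z\|_{\ell^1}.
\end{equation}

\emph{Step 3. Conclusion.}

Let $z=\cQ^{1/2}D\xi$ and $b=\cQ^{1/2}Du$. In both (i) and (ii) we have $|u|_{0,\Lambda}\le1$, so $|b_x|\le C$. The fields $\eta_j=\nabla(\xi_{>j}-\rho_j\xi)$ are uncorrelated with $z$, hence independent of it, and $\nabla\xi_{>j}=\eta_j+\rho_j\Pi z$. Jensen's inequality and Step 2 give $\E e^{\cN(\eta)}\le e^{C\mathsf s}$. Therefore
$$e^{C_*(\mu+\mathsf s)}\E w_\gamma(u+\xi_{>k})\le e^{C\mathsf s+\sum_j\nu_j(X_j,\nabla u)}\ \E\exp\Big(\frac12\sum_x(1-\kappa_x)|b_x+z_x|^2+\Phi(z)\Big).$$
The last integrand is convex in $z$, and the covariance of $z$ is an orthogonal projection. So the expectation increases if we replace $z$ by $\zeta$. After this replacement we complete the square at each site. With $v_x=\kappa_x^{-1}-1$ the expectation becomes
$$\prod_x\kappa_x^{-\frac12\dim\cG}e^{\frac12v_x|b_x|^2}\ \E e^{\Phi(\kappa^{-1/2}\zeta+vb)}
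\le e^{C\mu}\,\E\exp\Big(\Phi(\zeta)+C\sum_{x:\kappa_x<1}\kappa_x^{-1/2}|\zeta_x|\Big)\le e^{C(\mu+\mathsf s)}.$$
Here we used \eqref{eq:Phi} and the Cauchy--Schwarz inequality.

By \eqref{eq:semi}, the scales $j$ with $|u|_{j,\Lambda}\le1$ contribute at most $C\mathsf s$ to $\sum_j\nu_j(X_j,\nabla u)$. In case (i) these are all the scales. Taking $C_*$ large gives the second inequality in (i), and the first is Jensen's inequality. In case (ii) each remaining scale satisfies $L^{(N-j)d}<B^2$ and contributes at most $(n/\ell_j)^dB$. Their total contribution is bounded in terms of $L$ and $B$.
\end{proof}

\subsubsection{Functionals and norms}

A \emph{functional on $X$} is a complex function $K(\ph)$ that depends only on $(D\ph(x))_{x\in X}$ and is $C^3$ along test directions. On $\T_n$ the test directions are the periodic fields, and on $\Z^d$ they are all fields. No regularity in the tilt is required on $\T_n$. For small polymers at scales $k<N$ this distinction plays no role, since any field agrees with a periodic one on a cube of radius $3\ell_{k+1}$. Put
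$$|K|_{k,X,\ph}=\sum_{r=0}^3\frac1{r!}\sup\big\{|\partial^rK(\ph)(u_1,\dots,u_r)|:\ u_i\text{ test directions},\ |u_i|_{k,X}\le1\big\}.$$
This seminorm is submultiplicative, and it decreases when $k$ or $X$ increases. Define
$$\|K\|_{k,X}=\inf\big\{t\ge0:\ \text{there is }w\in\cW_k(X)\text{ with }|K|_{k,X,\ph}\le t\,w(\ph)\text{ for all }\ph\big\}.$$
Since $\cW_k(X)$ is closed under countable convex combinations and dominated by $\bar w$, this is a complete norm.

Let $\mathbf B_k$ be the Banach space of families $K=(K(X))_X$, indexed by the $k$-polymers and invariant under all lattice translations, where $K(X)$ is a functional on $X$ and
$$\|K\|_k=\ell_k^d\sum_{X\ni0}\frac{A^{s_k(X)-1}}{|X|}\|K(X)\|_{k,X}<\infty.$$
Translation invariance gives, for finite $\Delta\subset\Lambda$,
\begin{equation}\label{eq:sum}
\sum_{X\subset\Delta}A^{s_k(X)-1}\|K(X)\|_{k,X}\le|\Delta|\,\ell_k^{-d}\|K\|_k.
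\end{equation}
On a torus we define the polymer gas
$$\Xi_k(K,\ph)=\sum_{\{X_i\}}\prod_iK(X_i,\ph),$$
where the sum is over all sets of mutually $k$-separated $k$-polymers, including the empty set.

\subsubsection{Definition of the renormalisation map}

Let $K\in\mathbf B_k$, with $k<N$ if $\Lambda$ is a torus. Put $\tilde K(X,\ph)=\E K(X,\ph+\xi_{k+1})$. For small $X$ let $H_X(G)=\partial^2\tilde K(X,0)(u_G,u_G)$. With sums over the small polymers containing $0$, define
$$\lambda_kK=\sum\frac{\tilde K(X,0)}{|X|},\qquad\tau_kK\cdot G=\sum\frac{\partial\tilde K(X,0)u_G}{|X|},\qquad\pi_kK=\sum\frac{H_X}{|X|}.$$
These maps are linear. Since $|u_G|_{k,X}=\ell_k^{d/2}|G|$, (W3) and Lemma \ref{lem:gauss} give
\begin{equation}\label{eq:coeff}
|\lambda_kK|\le\ell_k^{-d}\|K\|_k,\qquad|\tau_kK|\le C\ell_k^{-d/2}\|K\|_k,\qquad|\pi_kK|\le C\|K\|_k.
\end{equation}

Property (W3) can absorb only exponentials of linear growth, so we truncate the quadratic terms before extracting them. Let $\sigma_k(G)=\ell_k^{-d/2}\sin(\ell_k^{d/2}G)$, taken entry by entry. For a quadratic form $q$, let $\iota_kq$ be the family with
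$$\iota_kq(\{x\},\ph)=\tfrac12q\big(\sigma_k(\nabla\ph(x))\big)$$
that vanishes on all other polymers. For small $X$ put
\begin{align*}
I(X,\ph)&=\tilde K(X,0)+\partial\tilde K(X,0)\ph+\frac1{2|X|}\sum_{x\in X}H_X\big(\sigma_k(\nabla\ph(x))\big),\\
J(X,\ph)&=I(X,\ph)-\iota_k\pi_kK(X,\ph).
\end{align*}
If $\ph$ is a field on $\T_n$ with tilt $G$, then
\begin{equation}\label{eq:J}
\sum_{X\text{ small}}J(X,\ph)=n^d(\lambda_kK+\tau_kK\cdot G).
\end{equation}
Indeed, the terms containing $\sigma_k$ cancel. The sum of the linear terms is a translation invariant linear functional, so $\ph$ may be replaced by the average of its translates, which is $u_G$ plus a constant.

For a $(k+1)$-polymer $U$ define
\begin{equation}\label{eq:T}
\mathbf T_k(K)(U,\ph)=\sum_{p,r\ge0}\frac{(-1)^r}{p!\,r!}\sum_{\substack{X_1,\dots,X_p\\Y_1,\dots,Y_r}}\ \prod_{i=1}^rJ(Y_i,\ph)\ \E\prod_{i=1}^pK(X_i,\ph+\xi_{k+1}).
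\end{equation}
Here the $X_i$ are mutually $k$-separated $k$-polymers, the $Y_i$ are arbitrary small $k$-polymers, and the union of all these sets is $U$.

The right side of \eqref{eq:T} makes sense for every finite set $U$. It factorises over the $(k+1)$-connected components of $U$, because each $X_i$ and $Y_i$ lies in one component and $\xi_{k+1}$ has range at most $\ell_{k+1}$. On a torus its sum over all $U\subset\Lambda$ is $e^{-\sum_YJ(Y,\ph)}\E\,\Xi_k(K,\ph+\xi_{k+1})$. By \eqref{eq:J} we obtain
\begin{equation}\label{eq:step}
\E\,\Xi_k(K,\ph+\xi_{k+1})=e^{n^d(\lambda_kK+\tau_kK\cdot G)}\,\Xi_{k+1}(\mathbf T_k(K),\ph).
\end{equation}

A subset of $\T_n$ of diameter at most $n/4$ lifts isometrically to $\Z^d$. We call a family on $\T_n$ and a family on $\Z^d$ \emph{compatible} if they agree on all such polymers. Near such a set, $\xi_{k+1}$ has the same law on both lattices. So compatible families have the same $\lambda_k$, $\tau_k$ and $\pi_k$. Formula \eqref{eq:T} involves only $\pi_kK$ and subsets of $U$, and hence $\mathbf T_k$ preserves compatibility.

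\subsubsection{Properties of the renormalisation map}

\begin{prop}[Single step estimate]\label{prop:step}
We have $\|\iota_kq\|_{k+1}\le C|q|$. There is $\epsilon_2>0$, independent of $k$ and $\Lambda$, such that $\mathbf T_k$ is holomorphic from $\{\|K\|_k<\epsilon_2\}$ to $\mathbf B_{k+1}$, with $\mathbf T_k(0)=0$ and
$$\|\mathbf T_k(K)-\mathbf T_k(K')-\iota_k\pi_k(K-K')\|_{k+1}\le CL^{-1}\|K-K'\|_k.$$
\end{prop}

\begin{proof}
Each entry of $\sigma_k(\nabla\ph(x))$ has seminorm at most $C\ell_k^{-d/2}$ at scale $k$, and at most $C\ell_{k+1}^{-d/2}(1+|\ph|_{k+1,\{x\}})$ at scale $k+1$. By \eqref{eq:semi} and (W3), for small $X$ and $w\in\cW_k(X)$ there is $w'\in\cW_{k+1}(X)$ with
\begin{equation}\label{eq:absorb}
(1+|\ph|_{k+1,X})^3\,\tilde w(\ph)\le Cw'(\ph).
\end{equation}
Taking $w=1$ gives the bound on $\iota_k$.

\emph{Step 1. The linear part.} The part of \eqref{eq:T} that is linear in $K$ is $\iota_k\pi_kK+E$. Here $E(X)=\tilde K(X)-I(X)$ for small $k$-polymers, $E(X)=\tilde K(X)$ for the other $k$-polymers, and $E$ vanishes elsewhere. We show that $\|E\|_{k+1}\le CL^{-1}\|K\|_k$.

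Suppose $|K(X)|_{k,X,\ph}\le t\,w(\ph)$ with $w\in\cW_k(X)$. Then $|\tilde K(X)|_{k,X,\ph}\le t\,\tilde w(\ph)$, so $\|\tilde K(X)\|_{k+1,X}\le\|K(X)\|_{k,X}$. If $X$ is not small, then $s_{k+1}(X)\le s_k(X)-1$ by \eqref{eq:size}. These polymers therefore contribute at most $L^dA^{-1}\|K\|_k=L^{-1}\|K\|_k$.

Now let $X$ be small. By construction,
$$E(X,0)=0,\qquad\partial E(X,0)=0,\qquad\partial^2E(X,0)(u_G,u_{G'})=0\quad\text{for all }G,G'.$$
We have $|H_X|\le C\ell_k^d\,t\,\tilde w(0)$. So by (W1), the second and third derivatives of $E(X)$ on the segment from $0$ to $\ph$ are bounded by $Ct\,\tilde w(\ph)$ when the directions are measured at scale $k$.

Let $|u|_{k+1,X}\le1$, and put $G=\nabla u(x_0)$ for some $x_0\in X$. Since $\diam X\le\ell_k$,
$$|u|_{k,X}\le L^{-d/2},\qquad|u_G|_{k,X}\le L^{-d/2},\qquad|u-u_G|_{k,X}\le CL^{-d/2-1}.$$
So when the directions are measured at scale $k+1$, the bound on $\partial^2E(X,0)$ gains a factor $CL^{-d-1}$, and the bound on $\partial^3E(X,\cdot)$ gains $L^{-3d/2}\le L^{-d-1}$. Taylor's formula now gives
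$$|E(X)|_{k+1,X,\ph}\le CL^{-d-1}t\,(1+|\ph|_{k+1,X})^3\,\tilde w(\ph).$$
By \eqref{eq:absorb}, $\|E(X)\|_{k+1,X}\le CL^{-d-1}\|K(X)\|_{k,X}$. The small polymers thus contribute at most $CL^{-1}\|K\|_k$.

\emph{Step 2. The full series.} We claim that for $\|K\|_k\le\epsilon_1$ the series \eqref{eq:T} converges absolutely in $\mathbf B_{k+1}$, and that the norms of its homogeneous parts add up to at most $C$.

For this estimate only, partition $\Lambda$ into boxes whose sides have between $\ell_{k+1}/2$ and $\ell_{k+1}$ sites, and call them cells. If $\Delta_0$ is a fixed cell and $h\ge0$ is translation invariant, then
$$\ell_{k+1}^d\sum_{U\ni0}\frac{h(U)}{|U|}\le C\sum_{U\cap\Delta_0\ne\emptyset}h(U).$$
Let $t$ be the number of cells that meet $U$, so that $s_{k+1}(U)\le t\le Cs_{k+1}(U)$. These cells form a connected set in a graph of bounded degree. There are at most $C^t$ such sets containing $\Delta_0$.

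For small $Y$ and every $y\in Y$ we have $|\ph|_{k,Y}\le|\ph|_{k+1,\{y\}}$. The bound on $\sigma_k$ at scale $k$ and Lemma \ref{lem:gauss} therefore give
$$|J(Y)|_{k+1,Y,\ph}\le j(Y)(1+|\ph|_{k+1,\{y\}}),\qquad j(Y)=C\|K(Y)\|_{k,Y}+C\ell_k^{-d}\|K\|_k\mathbf 1_{|Y|=1}.$$
Assign each small $Y$ to a cell that it meets. By \eqref{eq:sum}, the sum of $j(Y)$ over the polymers assigned to one cell is at most $CL^d\|K\|_k$.

Consider one term of \eqref{eq:T}, without the factor $1/(p!\,r!)$, and let $r_\Delta$ be the number of indices $i$ for which $Y_i$ is assigned to $\Delta$. The $\ell_{k+1}$-neighbourhoods of the cells have bounded overlap, so $\sum_\Delta|\ph|_{k+1,U\cap\Delta}\le C'\nu_{k+1}(U,\nabla\ph)$ for some constant $C'\ge1$. From $x^r\le r!\,(C')^re^{x/C'}$ we obtain
$$\prod_i|J(Y_i)|_{k+1,U,\ph}\le e^{t+\nu_{k+1}(U,\nabla\ph)}\prod_\Delta r_\Delta!\ \prod_iC'j(Y_i).$$
By (W2) and (W3), the norm $\|\cdot\|_{k+1,U}$ of the term is at most
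$$e^{Ct}\prod_i\|K(X_i)\|_{k,X_i}\ \prod_\Delta r_\Delta!\ \prod_iC'j(Y_i).$$
Let $b$ be a constant. For $L$ large in terms of $b$, subadditivity of $s_{k+1}$ and \eqref{eq:size} give
$$A^{s_{k+1}(U)}e^{Ct}\le e^{-bt}A^{2s_{k+1}(U)}\le e^{-bt}A^{2r}\prod_iA^{s_k(X_i)+1}.$$

Now fix the $t$ cells. Sum over all $X_i$ contained in their union and all $Y_i$ assigned to them, with the factors $1/(p!\,r!)$, dropping all other constraints. If $\epsilon_1$ is small, then by \eqref{eq:sum} the sum over $p$ and the $X_i$ is at most $\exp(tA^2L^d\|K\|_k)\le e^t$. In the sum over $r$ and the $Y_i$, the factor $\prod_\Delta r_\Delta!/r!$ cancels the multinomial coefficient. This sum is thus at most
$$\Big(\sum_{i\ge0}(CA^2L^d\|K\|_k)^i\Big)^t\le2^t.$$
The total is at most $C\sum_t(2eC)^te^{-bt}$, which is bounded for a suitable $b$. This proves the claim.

Thus $\mathbf T_k$ is a convergent power series without constant term. By Cauchy's estimate, its part of degree at least two has Lipschitz constant at most $C\epsilon_2/\epsilon_1^2$ on the ball of radius $\epsilon_2\le\epsilon_1/2$. Take $\epsilon_2=\epsilon_1^2/L$.
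\end{proof}

\subsubsection{The initial step}

Integrating the white noise $\xi_0$ supplies the regularity that the potential lacks. For a $0$-polymer $X$ put
$$K_0(X,\ph)=\E\sum_{Y\cup(Y'+S)=X}\ \prod_{x\in Y}\cK\big(D(\ph+\xi_0)(x)\big)\prod_{x\in Y'}\Theta_x(\ph+\xi_0),$$
where the sum is over pairs of sets $Y,Y'$. The families on $\T_n$ and on $\Z^d$ are compatible. Expanding the product in $\cZ_n$ and using the independence of $\xi_0$ at different sites gives
\begin{equation}\label{eq:start}
\cZ_n(\cK,\Theta,u)=\E\,\Xi_0(K_0,u+\xi_{>0}).
\end{equation}

\begin{lemma}\label{lem:init}
Let $M=C_*+1+\omega_0^{-1}$. If $\delta=\max(\|\cK\|_M,\|\Theta\|_\infty^{1/|S|})$ is small in terms of $L$, then $\|K_0\|_0\le C\delta$, and $K_0\in\mathbf B_0$ is holomorphic in $(\cK,\Theta)$. If $\Lambda=\Z^d$, $\Theta=0$ and $\|\cK\|_{M+1}$ is small, then the family $K_0$ built from $\cK_G$ is a $C^\infty$ function of $G$ near $0$ with values in $\mathbf B_0$.
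\end{lemma}

\begin{proof}
Put
$$h(z)=\sum_{i\ge1}2^{-i}e^{-C_*i}e^{\frac12(1-1/i)\cQ(z)}.$$
The term $i=1$ shows that $1\le Ch$. The term $i=\lfloor|z|\rfloor+1$ shows that $e^{\cQ(z)/2-M|z|}\le Ch(z)$. There are at most $4^{|X|}$ pairs $(Y,Y')$, and $|Y|+|S||Y'|\ge|X|$. So the integrand in $K_0(X,\ph)$ is bounded by
$$(C\delta)^{|X|}\prod_{x\in X}h\big(D(\ph+\xi_0)(x)\big).$$
The last product is at most a fixed convex combination of the functions
\begin{equation}\label{eq:mix}
e^{-C_*\sum_{\kappa_x<1}\kappa_x^{-1}}\exp\Big(\frac12\sum_{x\in X}(1-\kappa_x)\cQ\big(D(\ph+\xi_0)(x)\big)\Big).
\end{equation}

Let $\hat X=X+\{0,\dots,R_0\}^d$, and let $u_1,\dots,u_r$ be test directions with $|u_i|_{0,X}\le1$. On each nearest-neighbour component of $\hat X$ we subtract a constant from $u_i$ so that $|u_i|\le C|X|$ on $\hat X$. This does not change $Du_i$ on $X$. By shifting $\xi_0$ we move the derivatives in these directions onto the Gaussian density. This shows that they exist, and it multiplies the integrand by a factor of size at most $C_r|X|^{2r}(1+\|\xi_0\|_{\ell^2(\hat X)})^r$.

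When the law of $\xi_0|_{\hat X}$ is tilted by \eqref{eq:mix}, it stays Gaussian, with inverse covariance at least $2a_0-a_0=a_0$. Its mean has $\ell^2$ norm at most $C|X|^{1/2}|\ph|_{0,X}$. The tilted expectation of the extra factor is therefore at most
$$C_r|X|^{3r}(1+|\ph|_{0,X})^r\le C_r|X|^{3r}e^{\nu_0(X,\nabla\ph)}.$$
Using the labels $(\kappa,X)$ and $s_0(X)\le|X|$, we get for every $r$
\begin{equation}\label{eq:allder}
|\partial^rK_0(X,\ph)(u_1,\dots,u_r)|\le C_r|X|^{3r}(C\delta)^{|X|}w_X(\ph),
\end{equation}
with a weight $w_X\in\cW_0(X)$ that does not depend on $r$, $\cK$ or $\Theta$.

At most $C^t$ polymers with $t$ sites contain $0$, so $\|K_0\|_0\le C\sum_{t\ge1}A^{t-1}(C\delta)^t\le C\delta$. Each $K_0(X)$ is a bounded polynomial in $(\cK,\Theta)$ and the series converges uniformly. This gives holomorphy.

For $|G|\le\omega_0$ we have $\|\cK_G\|_M\le e^{C|G|}\|\cK\|_{M+1}$. The family built from $\cK_G$ is $K_0(X,\ph+u_G)$, and on $\Z^d$ linear fields are test directions. So \eqref{eq:allder}, applied to $\cK_G$, bounds all derivatives in $G$ summably and with the same weights. Taylor's formula gives the last assertion.
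\end{proof}

\subsection{The global flow}

The \emph{flow} of $K_0$ is the sequence $K_{k+1}=\mathbf T_k(K_k)$. Let $K_k^q$ be the flow that starts from the data $\cK=\cK^q$, $\Theta=0$. We first control these flows by means of their explicit partition functions.

\begin{lemma}[Quadratic flows]\label{lem:quad}
There is $\epsilon_3>0$ such that for $|q|,|q'|<\epsilon_3$ the following holds on every $\Lambda$ and at all scales. The flow $K^q_k$ is holomorphic in $q$, satisfies $\|K_k^q\|_k<\epsilon_2/2$, $K_k^0=0$ and $\tau_kK_k^q=0$, and
$$\|K_k^q-K_k^{q'}\|_k\le C|q-q'|,\qquad|\pi_k(K_k^q-K_k^{q'})+q-q'|\le CL^{-1}|q-q'|.$$
\end{lemma}

\begin{proof}
The map $q\mapsto\cK^q\in\mathbf E_M$ is holomorphic near $0$, and $\|\cK^q\|_M\le C|q|$. So $\|K_0^q\|_0\le C|q|$. The functionals $K_0^q(X)$ are even in $\ph$, and $\mathbf T_k$ preserves evenness. Hence $\tau_kK^q_k=0$.

We prove by induction that $\|K_k^q\|_k\le C_1|q|$ on all lattices simultaneously, for a constant $C_1\ge1$ and $C_1|q|<\epsilon_2/2$. Assume this up to scale $k$, and consider the torus of side $n=100\ell_{k+1}$. Since $\sum_x\nabla\xi_{\le k+1}(x)=0$, the expectation $\E\exp(-\frac12\sum_xq(G+\nabla\xi_{\le k+1}(x)))$ depends on $G$ only through the factor $e^{-n^dq(G)/2}$. By the definition of $K_0^q$ and \eqref{eq:step}, this says that
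\begin{equation}\label{eq:ward}
\Xi_{k+1}(K^q_{k+1},u_G)=e^{-n^dq(G)/2}\,\Xi_{k+1}(K^q_{k+1},0).
\end{equation}

Let $|G|\le\ell_{k+1}^{-d/2}$. By Lemma \ref{lem:gauss}(i) and \eqref{eq:sum}, every $K\in\mathbf B_{k+1}$ satisfies $\sum_X|K(X,u_G)|\le100^d\|K\|_{k+1}$. Hence
$$\Xi_{k+1}(K,u_G)=1+\sum_XK(X,u_G)+O(\|K\|_{k+1}^2)\qquad\text{for }\|K\|_{k+1}\le1.$$
By Proposition \ref{prop:step}, $K^q_{k+1}=\iota_k\pi_kK_k^q+O(C_1|q|/L)$. We insert this into \eqref{eq:ward} and use $C_1|q|\le1/L$ to get
$$n^d\,(\pi_kK_k^q)(\sigma_k(G))=-n^dq(G)+O(C_1|q|/L).$$
Since $|\sigma_k(G)-G|\le L^{-d}|G|$, it follows that
\begin{equation}\label{eq:piq}
|\pi_kK_k^q+q|\le CC_1|q|/L.
\end{equation}
By compatibility, $\pi_kK^q_k$ is the same on $\Z^d$ and on all tori with $N>k$. On each of them Proposition \ref{prop:step} gives $\|K^q_{k+1}\|_{k+1}\le C|q|+CC_1|q|/L$. This is at most $C_1|q|$ if we choose first $C_1$ and then $L$ large.

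The two Lipschitz bounds follow, on a ball of half the radius, by applying Cauchy's estimate to the bound just proved and to \eqref{eq:piq}.
\end{proof}

\begin{prop}[Existence of the global flow]\label{prop:global}
There are $\epsilon_4>0$ and a holomorphic map $K_0\mapsto q$ on the ball of radius $\epsilon_4$ in $\mathbf B_0(\Z^d)$ with the following property. If $\|K_0\|_0\le\delta<\epsilon_4$, then the flow $K_k$ stays in the ball of radius $\epsilon_2$, is holomorphic in $K_0$, and satisfies
\begin{equation}\label{eq:shadow}
|q|\le C\delta,\qquad\|K_k-K_k^q\|_k\le C\delta L^{-k/2}\quad(k\ge0).
\end{equation}
For $k\le N$ the same bound holds, with the same $q$, for the flow of any compatible family on $\T_n$ of norm at most $\delta$.
\end{prop}

\begin{proof}
Define
$$q_0=0,\qquad q_{k+1}=q_k-\pi_k(K_k-K_k^{q_k}),\qquad\delta_k=\|K_k-K_k^{q_k}\|_k.$$
Assume that $\delta_j\le\delta L^{-j/2}$ for $j\le k$, which is true for $k=0$. Then $|q_{j+1}-q_j|\le C\delta_j$ by \eqref{eq:coeff}. Hence $|q_{k+1}|$ and $\|K_k\|_k$ are at most $C\delta$, so Proposition \ref{prop:step} and Lemma \ref{lem:quad} apply if $\epsilon_4$ is small. The lemma gives $\|K_k-K_k^{q_{k+1}}\|_k\le C\delta_k$ and
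$$|\pi_k(K_k-K_k^{q_{k+1}})|=|q_k-q_{k+1}+\pi_k(K_k^{q_k}-K_k^{q_{k+1}})|\le CL^{-1}\delta_k.$$
We apply Proposition \ref{prop:step} to $K_k$ and $K_k^{q_{k+1}}$ and obtain $\delta_{k+1}\le CL^{-1}\delta_k\le L^{-1/2}\delta_k$. This closes the induction.

The holomorphic maps $q_k$ therefore converge uniformly to a limit $q$, with $|q-q_k|\le C\delta L^{-k/2}$. Lemma \ref{lem:quad} now gives \eqref{eq:shadow}. On $\T_n$ the recursion produces the same $q_0,\dots,q_N$ by compatibility, and the same estimates apply.
\end{proof}

\subsection{Back to finite volume and proof of Theorem \ref{thm:rep}}

Take $M$ and $K_0$ from Lemma \ref{lem:init}, so that $\|K_0\|_0\le C\epsilon$ on all lattices. For small $\epsilon$, let $q$ be given by Proposition \ref{prop:global}. Using the flows on $\Z^d$, define
$$\lambda=\sum_{k\ge0}\lambda_k(K_k-K_k^q),\qquad\tau=\sum_{k\ge0}\tau_k(K_k-K_k^q).$$
By \eqref{eq:coeff} and \eqref{eq:shadow} both series converge uniformly. So $\lambda,\tau,q$ are bounded holomorphic functions of $K_0\in\mathbf B_0(\Z^d)$, and they are real for real data. Together with Lemma \ref{lem:init} this gives their holomorphy in $(\cK,\Theta)$, the bounds on $q$, and assertion (c).

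Let $u$ be a field on $\T_n$ as in (b), with tilt $G$. Then $|u|_{N,\Lambda}\le B$ and $|G|\le Bn^{-d/2}$. We assume $B\le L^{Nd/2}$, which holds for large $n$, and for all $n$ if $B=0$. Put
$$\cY(K,u)=\E\,\Xi_N(K,u+\xi_{N+1}).$$
From (W2), Lemma \ref{lem:gauss}(ii), \eqref{eq:sum} and $n<100L\ell_N$ we get
\begin{equation}\label{eq:Y}
\cY(0,u)=1,\qquad|\cY(K,u)-\cY(K',u)|\le C_{L,B}\|K-K'\|_N\quad\text{if }\|K\|_N,\|K'\|_N\le1.
\end{equation}
The same lemma shows that each $\Xi_k(K_k,u+\xi_{>k})$ is integrable. We can therefore iterate \eqref{eq:step}, starting from \eqref{eq:start}, and find
$$\cZ_n(\cK,\Theta,u)=\exp\Big(n^d\sum_{k<N}(\lambda_kK_k+\tau_kK_k\cdot G)\Big)\cY(K_N,u).$$
The same formula holds for $\cK^q$. By compatibility the coefficients with $k<N$ equal those on $\Z^d$. Hence
$$1+\cR_n(u)=\exp\Big(-n^d\sum_{k\ge N}\big(\lambda_k(K_k-K_k^q)+\tau_k(K_k-K_k^q)\cdot G\big)\Big)\,\frac{\cY(K_N,u)}{\cY(K_N^q,u)},$$
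where the exponent refers to $\Z^d$ and the quotient to $\T_n$.

By \eqref{eq:coeff} and \eqref{eq:shadow}, the exponent has modulus at most $C_{L,B}\,\epsilon L^{-N/2}$. By \eqref{eq:Y} and \eqref{eq:shadow}, so does the difference between numerator and denominator. It remains to bound the denominator from below. For small $\epsilon$, \eqref{eq:Y} gives $|\cY(K_N^q,0)|\ge\frac12$. Since $\tau_kK_k^q=0$,
$$\frac{\cY(K_N^q,u)}{\cY(K_N^q,0)}=\frac{\cZ_n(\cK^q,u)}{\cZ_n(\cK^q,0)}
=\exp\Big(-\tfrac12(\nabla u,q\nabla u)+\tfrac12\big(q\nabla u,\nabla(\cA^q)^{-1}\nabla^*q\nabla u\big)\Big).$$
The last exponent has modulus at most $C\|\nabla u\|_{\ell^2}^2\le CB^2$. Altogether,
$$|\cR_n(u)|\le C_{L,B}\,\epsilon\,L^{-N/2}.$$
As $L$ is now fixed and $L^N$ is comparable to $n$, this proves (b). Taking $B=0$ and decreasing $\epsilon$ proves (a). \qed

\end{document}
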